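\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{oproblem}{Open Problem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\PP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\HH}{\mathcal H^{N-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title[A Minkowski theorem for differences of area measures]{A Minkowski theorem for differences of area measures\\ via circumscribed balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
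Let $S_0,\dots,S_{N-1}$ be the area measures of a convex body in $\R^N$, let $\lambda>0$, and let $c_0,\dots,c_{N-2}\geq0$ be not all zero. We prove that \emph{every} centred non-negative measure on the sphere equals $\lambda S_{N-1}(K)-\sum_j c_jS_j(K)$ for an admissible convex body $K$, unique up to translation. No symmetry, regularity, size or non-degeneracy condition is required. For instance, every balanced system of normal forces holds exactly one convex drop of given inner pressure. The result follows from a sharp inequality which contains both Minkowski's first inequality and the isoperimetric inequalities for the quermassintegrals. We obtain it by lifting $K$ to $\R^{N+1}$ through its circumscribed balls and then using optimal transport. As consequences, the isoperimetric profile of a convex container is jointly convex in the container and in the logarithm of the volume, for every quermassintegral, and the Minkowski problem for the Cheeger constant is solved.
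\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^N$, $N\geq2$, be a convex body, that is, a compact convex set with non-empty interior, and let $\lambda$ exceed its Cheeger constant. The problem
\[
\min_{E\subset\Omega}\big(P(E)-\lambda|E|\big)
\]
has a unique solution $\Omega_\lambda$. It is convex and $C^{1,1}$, and the sum $H$ of its principal curvatures is at most $\lambda$, with equality away from $\partial\Omega$ \cite{ACC,AC}. These are the level sets of the variational mean curvature of $\Omega$, whose optimal concavity was recently found by Gallo, Petitta and Squassina \cite{GPS}.

One may regard $\Omega_\lambda$ as a drop on which the walls exert the pressure $\lambda-H$. The Gauss map sends this pressure to the non-negative measure
\[
\lambda S_{N-1}(\Omega_\lambda)-(N-1)S_{N-2}(\Omega_\lambda),
\]
where $S_j$ is the $j$-th area measure. Which measures arise in this way, and does the measure determine the drop? Without the second term this is the classical Minkowski problem.

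We answer both questions, for lower order terms of any degree. Let $B$ be the unit ball, let $S=S_{N-1}$, and write the Steiner formulas as
\[
|K+sB|=\sum_{k=0}^{N}s^kP_k(K),\qquad S(K+sB)=\sum_{k=0}^{N-1}s^k\,\Sigma_k(K).
\]
Thus $P_1=P$, each $P_k$ is a multiple of a quermassintegral, and $\Sigma_k=\binom{N-1}{k}S_{N-1-k}$. Throughout the paper $\alpha_1,\dots,\alpha_{N-1}\geq0$ are fixed and not all zero, and
\[
\PP=\sum_{k=1}^{N-1}\alpha_kP_k,\qquad \cS=\sum_{k=1}^{N-1}\alpha_k\Sigma_k,\qquad H=\sum_{k=1}^{N-1}\alpha_k\sigma_k .
\]
Here $\sigma_k$ is the elementary symmetric function of a vector, or of the eigenvalues of a matrix, of any size. Let $h_K$ be the support function of $K$. For a.e.\ $\nu\in\Sp$ it has an Aleksandrov Hessian, whose restriction $R_K(\nu)$ to $\nu^\perp$ has the radii of curvature as eigenvalues.

\begin{definition}
Let $\lambda>0$. A convex body $K$ is \emph{$\lambda$-admissible} if $R_K>0$ and $H(R_K^{-1})\leq\lambda$ a.e.\ on $\Sp$. Its \emph{pressure measure} is
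\[
\mu_K:=\lambda S(K)-\cS(K).
\]
\end{definition}

The measure $\mu_K$ is non-negative, and it is \emph{centred}: $\int\nu\,d\mu_K(\nu)=0$. Our main result says that there is no other restriction.

\begin{theorem}\label{thm_mink}
Let $\lambda>0$ and let $\mu$ be a finite, non-negative, centred Borel measure on $\Sp$. Then there is a $\lambda$-admissible convex body $K$, unique up to translation, such that
\begin{equation}\label{eq_mink}
\lambda S(K)-\sum_{k=1}^{N-1}\alpha_k\Sigma_k(K)=\mu .
\end{equation}
\end{theorem}

\begin{remark}
In contrast with Minkowski's theorem, $\mu$ may be concentrated on a great subsphere. If $\alpha_{N-1}>0$, or if $\mu\geq\eta\HH$ for some $\eta>0$, every convex solution of \eqref{eq_mink} is admissible (Lemma \ref{lem_auto}). In general admissibility is needed for uniqueness (Example \ref{ex_cap}). Smooth positive densities give smooth solutions (Theorem \ref{thm_reg}).
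\end{remark}

The problem of prescribing a linear combination of area measures is discussed in \cite[Chapter 8]{Sch}. Equation \eqref{eq_mink} belongs to a class introduced by Krylov \cite{Kry}. On the sphere this class was studied by Guan and Zhang \cite{GZ}, who allow variable coefficients and lower leading order. They obtain existence for regular positive data invariant under a group without fixed points. Recent criteria for the Christoffel--Minkowski problem \cite{CM1,CM2} concern a single (mixed) area measure.

Theorem \ref{thm_mink} rests on the following inequality.

\begin{theorem}\label{thm_ineq}
Let $K$ be $\lambda$-admissible. For every convex body $L$,
\begin{equation}\label{eq_main}
\frac{\PP(L)}{|L|}\ \geq\ \frac{\PP(K)}{|K|}-\frac1{|K|}\int_{\Sp}(h_L-h_K)\,d\mu_K-\Big(\frac{\PP(K)}{|K|}-\lambda\Big)\log\frac{|L|}{|K|},
\end{equation}
with equality if and only if $L$ is a translate of $K$. In particular,
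\begin{equation}\label{eq_samevol}
\PP(L)+\int h_L\,d\mu_K\ \geq\ \PP(K)+\int h_K\,d\mu_K\qquad\text{if }|L|=|K|.
\end{equation}
\end{theorem}

When $K$ is a ball with $\mu_K=0$, \eqref{eq_samevol} is the isoperimetric inequality for $\PP$. As $\lambda\to\infty$ it becomes Minkowski's first inequality.

We give two applications to containers. In both, the competitors are convex bodies.

\begin{corollary}[Convexity of the isoperimetric profile]\label{cor_profile}
For $e^t\leq|\Omega|$ the problem
\[
I(\Omega,t):=\min\big\{\PP(L)/|L| : L\subset\Omega,\ |L|=e^t\big\}
\]
has a unique solution up to translation. For $0<\tau<1$,
\[
I\big((1-\tau)\Omega_0+\tau\Omega_1,\,(1-\tau)t_0+\tau t_1\big)\leq(1-\tau)I(\Omega_0,t_0)+\tau I(\Omega_1,t_1).
\]
\end{corollary}

For $1\leq k\leq N-1$ let $\Lambda_k(\Omega):=\min_{L\subset\Omega}P_k(L)/|L|$, and call the minimizers \emph{$k$-Cheeger sets}. By \cite{ACC,AC}, $\Lambda_1$ is the Cheeger constant.

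\begin{corollary}[Minkowski problem for Cheeger constants]\label{cor_cheeger}
Let $1\leq k\leq N-1$.
\begin{enumerate}
\item Every convex body has exactly one $k$-Cheeger set.
\item $\Lambda_k(\Omega_0+\Omega_1)^{-1/k}\geq\Lambda_k(\Omega_0)^{-1/k}+\Lambda_k(\Omega_1)^{-1/k}$, with equality if and only if the $k$-Cheeger sets of $\Omega_0$ and $\Omega_1$ are homothetic.
\item There is a measure $\pi_\Omega\geq0$ such that $\frac{d}{dt}\Lambda_k(\Omega+tL)|_{t=0^+}=-\int h_L\,d\pi_\Omega$ for all convex bodies $L$.
\item A finite measure $\pi\geq0$ is of the form $\pi_\Omega$ if and only if it is centred and not concentrated on a great subsphere. It determines the $k$-Cheeger set of $\Omega$ up to translation.
\end{enumerate}
\end{corollary}

For $k=1$, (1) is the theorem of Alter and Caselles \cite{AC}, and the inequality in (2) is in \cite[Lemma 4.4]{Fto}. For the ratio $P_k(\Omega)/|\Omega|$ itself the inequality is false in general \cite{FGM}. Statement (4) is the counterpart of the Minkowski theorems for capacity \cite{Jer} and torsion \cite{CF}.

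\begin{remark}[On the method]
The difficulty depends on the sign of $\PP(K)-\lambda|K|$. The uniqueness results of \cite{AC,BDG} concern volumes at least that of the Cheeger set, where the analogous quantity is non-positive. The numerical criteria for the related equations of K\"ahler geometry \cite{CS,Che,DP} assume the same sign, up to a small error. For $\mu=0$ the sign is the opposite one, and Theorem \ref{thm_ineq} has to cover both.

We write mixed volumes as integrals of Hessians over $\R^N$ and use a Brenier map, following Alesker, Dar and Milman \cite{ADM}. The negative terms in \eqref{eq_mink} can be controlled if the potential representing $K$ satisfies the cone condition of Song and Weinkove \cite{SW}. The key step is to construct such a potential for every admissible $K$, from the intersection of the balls of $\R^{N+1}$ whose equatorial sections contain $K$. This step is in the spirit of the convex envelope method \cite{ALL} and of Andrews' reflection argument for non-collapsing \cite{And}. Ball intersections are used to raise the dimension, for another purpose, in \cite{LO}.
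\end{remark}

\noindent\emph{Plan of the paper.} Section \ref{sec_prel} contains the background. The lifting is constructed in Section \ref{sec_lift}, and the results above are proved in Section \ref{sec_proof}. Section \ref{sec_further} treats regularity and lists open problems. Two examples are in the Appendix.

\section{Preliminaries}\label{sec_prel}

\noindent\emph{Notation.} Convex bodies converge in the Hausdorff metric. A body is \emph{smooth} if its support function is $C^\infty$ on the sphere and $R_K>0$. For $a\in\R^N$, $(a|i)$ is the vector obtained by deleting $a_i$.

\subsection{Area measures and first variations}

We use the following classical facts, for which we refer to \cite{Sch}.

\smallskip
\noindent(F1) The functional $P_k$ is continuous, monotone, translation invariant and homogeneous of degree $N-k$, and $P_k(K)\geq c|K|^{1-k/N}$. The measure $\Sigma_k(K)$ is non-negative, centred and weakly continuous in $K$, and $\Sigma_{N-1}=\HH$. Moreover $\frac{d}{dt}P_k(K+tL)|_{t=0^+}=\int h_L\,d\Sigma_k(K)$, and
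\begin{equation}\label{eq_var}
P_k(L)-P_k(K)=\int_0^1\!\!\int(h_L-h_K)\,d\Sigma_k\big((1-t)K+tL\big)\,dt .
\end{equation}

\noindent(F2) \cite[Lemma 7.5.3] If $\varphi\in C(\Sp)$ and $K_t=\{x: x\cdot\nu\leq h_K(\nu)+t\varphi(\nu)\ \forall\nu\}$, then $K_t\to K$ and $|K_t|=|K|+t\int\varphi\,dS(K)+o(t)$ as $t\to0$.

\smallskip
\noindent(F3) (Aleksandrov--Fenchel--Jessen, \cite[Section 8.1]{Sch}) Two convex bodies with the same $S_j$, for some $1\leq j\leq N-1$, are translates.

\smallskip
\noindent(F4) Bodies with fixed volume and bounded $\PP$ have bounded diameter. Indeed, let $b_1\geq\dots\geq b_N$ be the semi-axes of the John ellipsoid and let $\alpha_k>0$. Then $b_1\cdots b_{N-k}\leq C$ and $b_1\cdots b_N\geq c$, which bounds $b_N$ from below and hence $b_1$ from above.

\smallskip
\noindent(F5) If $\psi\in C^2(\R^N)$ is convex with recession function $\lim_{t\to\infty}\psi(t\,\cdot)/t=h_K$, then $\int_{\R^N}\det D^2\psi=|K|$. Indeed $\operatorname{int}K\subset\nabla\psi(\R^N)\subset K$, and almost every point of $K$ has a single preimage.

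\subsection{Admissible bodies}

Let $\Gamma$ be the set of positive definite matrices $R$ of order $N-1$ with $H(R^{-1})\leq\lambda$. Let $\widehat\Gamma$ be the set of symmetric matrices of order $N$ whose compression to every hyperplane lies in $\Gamma$.

Both sets are closed, convex, invariant under orthogonal conjugation, and stable under adding non-negative matrices. Convexity holds because $\sigma_k(R^{-1})^{-1/k}$ is concave \cite{ML}. Closedness holds because $\det R\geq c>0$ on $\Gamma$, by Maclaurin's inequality. By Cauchy's interlacing theorem,
\begin{equation}\label{eq_interlace}
R\in\Gamma,\quad R\leq rI\quad\Longrightarrow\quad R\oplus r\in\widehat\Gamma .
\end{equation}
For $G=\Gamma$ or $\widehat\Gamma$, a \emph{$G$-body} is a convex body of $\R^N$, respectively $\R^{N+1}$, with $R_K\in G$ a.e. The $\Gamma$-bodies are the $\lambda$-admissible ones.

\begin{lemma}\label{lem_smooth}
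Every $G$-body is a limit of smooth $G$-bodies. A convex body which is a limit of $G$-bodies is a $G$-body.
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth probability density on the rotation group, and let $K^\zeta$ have the smooth support function $\int h_K(\rho^{-1}\cdot)\zeta(\rho)\,d\rho$. Fatou's lemma for second difference quotients gives, for every $\nu$,
\[
R_{K^\zeta}(\nu)\geq\int\rho\,R_K(\rho^{-1}\nu)\,\rho^{-1}\zeta(\rho)\,d\rho .
\]
So $K^\zeta$ is a smooth $G$-body whenever $K$ is a $G$-body. It tends to $K$ as $\zeta$ runs through standard mollifiers at the identity.

If $K_n\to K$, the support functions of $K_n^\zeta$ converge in $C^2$, so $R_{K^\zeta}\in G$ everywhere. Moreover $R_{K^\zeta}(\nu)\to R_K(\nu)$ wherever $h_K$ has a second order expansion. Indeed, at scale $\delta$ the Taylor remainder is $o(\delta^2)$, while the second derivatives of $\zeta$ are $O(\delta^{-2})$ in $L^1$.
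\end{proof}

For a smooth body $\mu_K$ has density $(\lambda-H(R_K^{-1}))\det R_K$. By approximation, $\mu_K\geq0$ for all admissible bodies. We also need a partial converse.

\begin{lemma}\label{lem_auto}
If $\lambda S(K)\geq\cS(K)$ and $S(K)\geq\eta\HH$ for some $\eta>0$, then $K$ is $\lambda$-admissible.
\end{lemma}

\begin{proof}
The absolutely continuous part of $S(K+sB)$ has density $\det(R_K+sI)$. This is the standard description of the absolutely continuous part of a Monge--Amp\`ere measure, see \cite[Section 4]{Mc2}. Hence $\det R_K\geq\eta$ and $\lambda\det R_K\geq\sum_k\alpha_k\sigma_{N-1-k}(R_K)=H(R_K^{-1})\det R_K$ a.e.
\end{proof}

\section{A lifting result: circumscribed balls}\label{sec_lift}

This section contains the geometric step, which uses rotation invariance in an essential way. We identify $\R^N$ with $\R^N\times\{0\}\subset\R^{N+1}$.

\begin{proposition}\label{prop_lift}
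Every smooth $\lambda$-admissible body $K$ is the orthogonal projection of a $\widehat\Gamma$-body $\widehat K\subset\R^{N+1}$.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the set of pairs $(z,r)\in\R^N\times\R$ with $h_K(\nu)\leq z\cdot\nu+r$ on $\Sp$, that is, with $K\subset z+rB$. Let $\widehat K$ be the intersection of the closed balls of $\R^{N+1}$ with centre $z$ and radius $r$, for $(z,r)\in\mathcal B$. Let $\widehat h$ be its support function. The concave envelope of $h_K|_{\Sp}$ on $B$ is
\[
f(p)=\inf_{(z,r)\in\mathcal B}(z\cdot p+r)=\max\Big\{\sum_i\theta_ih_K(\nu_i):\ \nu_i\in\Sp,\ \theta_i>0,\ \sum_i\theta_i=1,\ \sum_i\theta_i\nu_i=p\Big\}.
\]
For $|p|<1$ the infimum is attained. For optimal $(z,r)$ and $(\theta_i,\nu_i)$ we have $h_K(\nu_i)=z\cdot\nu_i+r$, and therefore $z+r\nu_i\in K$.

\emph{Step 1: $\widehat h(q)=f(p)$ for every unit vector $q=(p,s)$.} Clearly $\widehat h(q)\leq f(p)$. If $|p|=1$, equality holds because $f(p)=h_K(p)$ and $K\subset\widehat K$. If $|p|<1$, then for every $(z',r')\in\mathcal B$
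\[
r'^2\geq\sum_i\theta_i|z+r\nu_i-z'|^2=|z-z'|^2+2r(z-z')\cdot p+r^2=|z+rq-z'|^2 .
\]
Thus $z+rq\in\widehat K$ and $\widehat h(q)\geq z\cdot p+r=f(p)$. In particular $\widehat K$ has non-empty interior and projects onto $K$.

\emph{Step 2: a lower bound for $\widehat h$.} Fix a unit vector $q=(p,s)$ with $s\neq0$ at which $\widehat h$ is twice differentiable, and take optimal data as above. The function $g(\nu)=z\cdot\nu+r-h_K(\nu)$ is non-negative on $\Sp$ and vanishes at $\nu_i$. Its spherical Hessian there is
\[
rI-R_i\geq0,\qquad R_i:=R_K(\nu_i).
\]
Let $v\perp q$ be a unit vector and $q(t)=q\cos t+v\sin t$. Let $p(t)$ and $v'$ be the projections of $q(t)$ and $v$ onto $\R^N$.

We move the points $\nu_i$ so that the segments from $p(t)$ to $\nu_i(t)$ keep their directions. Since $\nu_i\cdot(\nu_i-p)>0$, for small $t$ there are smooth functions $c_i(t)$ with $c_i(0)=1$ and
\[
\nu_i(t):=p(t)+c_i(t)(\nu_i-p)\in\Sp .
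\]
Their initial velocities are
\[
\xi_i=v'-\gamma_i(\nu_i-p),\qquad\gamma_i=\frac{v\cdot\nu_i}{1-\nu_i\cdot p}.
\]
Let $\theta_i(t)$ be the probability weights proportional to $\theta_i/c_i(t)$. Then $\sum_i\theta_i(t)\nu_i(t)=p(t)$, and Step 1 gives
\[
\widehat h(q(t))\geq\sum_i\theta_i(t)h_K(\nu_i(t))=z\cdot p(t)+r-\frac{t^2}2\sum_i\theta_i(rI-R_i)(\xi_i,\xi_i)+o(t^2),
\]
with equality at $t=0$. Applying $\frac{d^2}{dt^2}+1$ at $t=0$, we get
\begin{equation}\label{eq_lower}
R_{\widehat K}(q)(v,v)\geq\sum_i\theta_i\big[R_i(\xi_i,\xi_i)+r(1-|\xi_i|^2)\big].
\end{equation}

\emph{Step 3: reflections.} Let $O_i$ be the reflection of $\R^{N+1}$ that exchanges $q$ and $\nu_i$. It maps $q^\perp$ isometrically onto $T_{\nu_i}\Sp\oplus\R e_{N+1}$. Since $|\nu_i-q|^2=2(1-\nu_i\cdot p)$, we have $O_iv=v-\gamma_i(\nu_i-q)$. So $O_iv$ is a unit vector whose projection onto $\R^N$ is $\xi_i$. Hence \eqref{eq_lower} reads
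\[
R_{\widehat K}(q)\geq\sum_i\theta_i\,O_i^{T}(R_i\oplus r)\,O_i .
\]
By \eqref{eq_interlace} and the properties of $\widehat\Gamma$, it follows that $R_{\widehat K}(q)\in\widehat\Gamma$.
\end{proof}

\section{Optimal transport: proof of the main results}\label{sec_proof}

\subsection{The inequality}

We prove a perturbed form of \eqref{eq_main}, which yields the equality case without any regularity assumption.

Fix $j$ with $\alpha_j>0$ and $\varphi\in C^\infty(\Sp)$. Extend $\varphi$ to a smooth $1$-homogeneous function $\widehat\varphi$ on $\R^{N+1}\setminus\{0\}$. After multiplying $\varphi$ by a small constant, we may assume $\pm D^2\widehat\varphi(q)\leq D^2|q|$. Let $\eps$ be so small that
\[
\vartheta:=(1+|\eps|)^j-1\leq\tfrac12,
\]
and let $W_\eps\subset\R^N$ have support function $1+\eps\varphi$. Define $\PP^\eps$ as $\PP$, with $P_j(L)$ replaced by the coefficient of $s^j$ in $|L+sW_\eps|$. Set
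\[
D^\eps(K,L):=\frac{\PP^\eps(L)}{|L|}-\frac{\PP^\eps(K)}{|K|}+\frac1{|K|}\int(h_L-h_K)\,d\mu_K+\Big(\frac{\PP(K)}{|K|}-\lambda\Big)\log\frac{|L|}{|K|}.
\]

\begin{proposition}\label{prop_pert}
If $K$ is $\lambda$-admissible, then $D^\eps(K,L)\geq-\vartheta^2\,\PP(K)/|K|$ for every convex body $L$.
\end{proposition}

\begin{proof}
All terms are continuous in $K$. By Lemma \ref{lem_smooth} and Proposition \ref{prop_lift}, we may assume that $K$ is the projection of a \emph{smooth} $\widehat\Gamma$-body $\widehat K$.

\emph{Step 1: the potentials.} For $y\in\R^N$ let
\[
\psi(y)=h_{\widehat K}(y,1),\qquad\chi_\eps(y)=\sqrt{1+|y|^2}+\eps\widehat\varphi(y,1).
\]
These are smooth convex functions with recession functions $h_K$ and $h_{W_\eps}$. Put $M=D^2\psi$, $F_\eps=D^2\chi_\eps$ and $F=F_0$, so that $(1-|\eps|)F\leq F_\eps\leq(1+|\eps|)F$.

Let $q=(y,1)/|(y,1)|$. Up to a common factor, $M$ and $F$ are the pullbacks of $R_{\widehat K}(q)$ and of the identity under the orthogonal projection $\R^N\to q^\perp$, which is an isomorphism. So the eigenvalues $a=(a_1,\dots,a_N)$ of $M^{-1}F$ are those of $R_{\widehat K}(q)^{-1}$. The definition of $\widehat\Gamma$ gives the cone condition
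\begin{equation}\label{eq_cone}
w_i:=\lambda-H(a|i)\geq0,\qquad i=1,\dots,N.
\end{equation}

By (F5), $dm=|K|^{-1}\det M\,dy$ is a probability measure with positive density. By the Brenier--McCann theorem \cite{Mc1}, there is a convex function $u$ on $\R^N$ whose gradient pushes $m$ to the uniform probability on $L$. Its recession function is $h_L$. By \cite[Theorem 4.4]{Mc2}, its Aleksandrov Hessian satisfies
\begin{equation}\label{eq_MA}
\det D^2u=\frac{|L|}{|K|}\det M\qquad\text{a.e.}
\end{equation}

\emph{Step 2: integral formulas.} Let $F^{(j)}=F_\eps$, let $F^{(k)}=F$ for $k\neq j$, and write $[s^k]$ for the coefficient of $s^k$. For a matrix $U\geq0$ define
\[
E^\eps(U)=\sum_k\alpha_k[s^k]\det(U+sF^{(k)}),\qquad T(U)=\frac{d}{dt}\Big|_{t=0}\big(\lambda\det(M+tU)-E^0(M+tU)\big).
\]
At a given point choose a basis in which the quadratic forms $M$ and $F$ are $I$ and $\operatorname{diag}(a)$. In this basis $T(U)/\det M=\sum_iw_iU_{ii}$. Thus $T(U)\geq0$ by \eqref{eq_cone}. Also $E^\eps(U)\geq0$.

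Let $u_\delta$ be a mollification of $u$; it has the same recession function. Apply (F5) to $t_0\psi+t_1u_\delta+s\chi_\eps$ and to $t_0\psi+t_1u_\delta+s\chi_0$, and compare coefficients. This gives
\[
\PP^\eps(K)=\int E^\eps(M),\qquad\int h_K\,d\mu_K=\int T(M),
\]
and the same formulas with $\PP^\eps(L)$, $h_L$ and $D^2u_\delta$ in place of $\PP^\eps(K)$, $h_K$ and the argument $M$. Since $D^2u_\delta\to D^2u$ a.e., Fatou's lemma yields
\[
\PP^\eps(L)\geq\int E^\eps(D^2u),\qquad\int h_L\,d\mu_K\geq\int T(D^2u).
\]

In the basis above write $D^2u=e^{\ell}$, with $\ell$ symmetric. By \eqref{eq_MA}, $\tr\ell=\log(|L|/|K|)$. On the exterior power $\bigwedge^k\R^N$ set
\[
Y_k=\textstyle\bigwedge^kF,\qquad Y_k^\eps=\bigwedge^kF^{(k)},\qquad\ell_k=\log\bigwedge^ke^\ell .
\]
In the basis indexed by the sets $J$ of $k$ indices, $Y_k$ is diagonal with entries $\prod_{i\in J}a_i$, and the diagonal entries of $\ell_k$ are $\sum_{i\in J}\ell_{ii}$. Also $E^\eps(D^2u)/\det D^2u=\sum_k\alpha_k\tr(Y_k^\eps e^{-\ell_k})$. Using \eqref{eq_MA} and $\int H(a)\,dm=\PP(K)/|K|$, we obtain $D^\eps(K,L)\geq\int\Phi\,dm$, where
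\[
\Phi=\sum_k\alpha_k\tr\big(Y_k^\eps(e^{-\ell_k}-I)\big)+\sum_iw_i(e^\ell-I)_{ii}+(H(a)-\lambda)\tr\ell .
\]

\emph{Step 3: the pointwise estimate.} We have $e^\ell-I\geq\ell$ and $w_i\geq0$. So the last two terms of $\Phi$ add up to at least
\[
\sum_i\big(H(a)-H(a|i)\big)\ell_{ii}=\sum_k\alpha_k\tr(Y_k\ell_k).
\]
Consequently
\[
\Phi\geq\sum_k\alpha_k\tr\big(Y_k^\eps(e^{-\ell_k}-I)+Y_k\ell_k\big).
\]
Compute each trace in an eigenbasis of $\ell_k$. We have $(1-\vartheta)Y_k\leq Y_k^\eps\leq(1+\vartheta)Y_k$, and
\[
(1+\beta)(e^{-x}-1)+x\geq\log(1+\beta)-\beta\geq-\beta^2\qquad(x\in\R,\ |\beta|\leq\tfrac12).
\]
It follows that $\Phi\geq-\vartheta^2\sum_k\alpha_k\tr Y_k=-\vartheta^2H(a)$. Integration against $m$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ineq}]
The case $\eps=0$ of Proposition \ref{prop_pert} is \eqref{eq_main}. Translates give equality because $\mu_K$ is centred.

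Suppose that $D^0(K,L)=0$. Since $D^\eps(K,L)\geq-C\eps^2$, its derivative at $\eps=0$ vanishes. From $\frac{d}{d\eps}|L+sW_\eps|\,\big|_{\eps=0}=s\int\varphi\,dS(L+sB)$ we get
\begin{equation}\label{eq_deps}
\frac{d}{d\eps}\Big|_{\eps=0}\PP^\eps(L)=\alpha_j\int\varphi\,d\Sigma_{j-1}(L).
\end{equation}
As $\varphi$ is arbitrary, $S_{N-j}(L)/|L|=S_{N-j}(K)/|K|$. By (F3), $L$ is a translate of $cK$, where $c^{N-j}=|L|/|K|$. Then $c^{N-j}=c^N$, so $c=1$.
\end{proof}

\subsection{The Minkowski problem}

The next lemma provides the admissible bodies to which we apply Theorem \ref{thm_ineq}.

\begin{lemma}\label{lem_exist}
In each of the following cases there are $\lambda>0$ and a $\lambda$-admissible body $K$ with the stated properties.
\begin{enumerate}
\item[(a)] Given a centred measure $\mu\geq0$ and $v>0$: $|K|=v$ and $\mu_K=\mu$.
\item[(b)] Given $\Omega$ and $0<v<|\Omega|$: $|K|=v$, and
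\begin{equation}\label{eq_slack}
K\subset\Omega,\qquad\int(h_\Omega-h_K)\,d\mu_K=0.
\end{equation}
\item[(c)] Given $\Omega$: \eqref{eq_slack} holds and $\lambda=\PP(K)/|K|=\min_{L\subset\Omega}\PP(L)/|L|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu=0$ in (b) and (c). For $\eta>0$ let
\[
J_\eta(L)=\PP(L)+\int h_L\,d\mu+\eta P_{N-1}(L).
\]
In (a), let $K$ minimize $J_\eta$ among bodies of volume $v$. In (b), do the same among subsets of $\Omega$. In (c), let $K$ minimize $J_\eta(L)/|L|$ among subsets of $\Omega$. Minimizers exist by (F1) and (F4).

In (a), let $\mathcal C=C(\Sp)$ and $\varphi_0=1$. Otherwise let $\varphi_0=h_\Omega-h_K$, and let $\mathcal C$ be the convex cone of continuous $\varphi$ with $\varphi\leq c\varphi_0$ for some $c\geq0$. For $\varphi\in\mathcal C$ and small $t>0$, the bodies $K_t$ of (F2) stay in the container, if there is one. Since $h_{K_t}\leq h_K+t\varphi$, \eqref{eq_var} gives
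\[
J_\eta(K_t)\leq J_\eta(K)+t\int\varphi\,d\omega+o(t),\qquad\omega:=\cS(K)+\mu+\eta\HH .
\]
We claim that, for some $\lambda_\eta\geq0$,
\begin{equation}\label{eq_lagr}
\int\varphi\,d\big(\omega-\lambda_\eta S(K)\big)\geq0\qquad\text{for all }\varphi\in\mathcal C .
\end{equation}
In (c) this is immediate, with $\lambda_\eta=J_\eta(K)/|K|$.

In (a) and (b), shrinking a body about an interior point lowers $J_\eta$, so $K$ also minimizes among competitors of volume at least $v$. Thus $\int\varphi\,dS(K)>0$ implies $\int\varphi\,d\omega\geq0$. In other words, the planar convex cone $\{(\int\varphi\,dS(K),\int\varphi\,d\omega):\varphi\in\mathcal C\}$ misses the open fourth quadrant. Separating the two sets gives \eqref{eq_lagr}, provided $\int\varphi_0\,dS(K)>0$. This is clear in (a). In (b), Minkowski's first inequality gives
\[
\int\varphi_0\,dS(K)\geq Nv^{1-1/N}\big(|\Omega|^{1/N}-v^{1/N}\big)>0.
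\]

Testing \eqref{eq_lagr} with $\varphi\leq0$ and with $\varphi_0$, we find
\[
\lambda_\eta S(K)\geq\omega,\qquad\int\varphi_0\,d\big(\lambda_\eta S(K)-\omega\big)=0 .
\]
By Lemma \ref{lem_auto}, $K$ is $\lambda_\eta$-admissible.

Let $\eta\to0$. The numbers $\lambda_\eta$ are bounded, by the last identity in (a) and (b) and by minimality in (c). Along a subsequence, and after translations in (a), the minimizers converge to a convex body $K$ and $\lambda_\eta\to\lambda$. In (c) the volumes are bounded below by (F1). We have $\lambda>0$ because $\lambda S(K)\geq\cS(K)\neq0$. By Lemma \ref{lem_smooth}, $K$ is $\lambda'$-admissible for all $\lambda'>\lambda$, hence $\lambda$-admissible. The remaining properties pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_mink}]
Let $J(L)=\PP(L)+\int h_L\,d\mu$, and let $e(v)$ be the infimum of $J$ at volume $v$. The integral is non-negative because $\mu$ is centred.

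Suppose that $K$ is $\lambda$-admissible with $\mu_K=\mu$ and $|K|=v$. By Theorem \ref{thm_ineq} it is, up to translation, the only minimizer of $J$ at volume $v$. The function $e_K(w):=J((w/v)^{1/N}K)$ is strictly concave, satisfies $e_K\geq e$, and equals $e$ at $v$. Moreover
\begin{equation}\label{eq_slope}
e_K'(v)=\frac1{Nv}\Big(\sum_k(N-k)\alpha_kP_k(K)+\int h_K\,d\mu\Big)=\frac{\lambda}{Nv}\int h_K\,dS(K)=\lambda .
\end{equation}

\emph{Uniqueness.} If two solutions had volumes $v\neq w$, strict concavity would give both
\[
e(w)<e(v)+\lambda(w-v)\qquad\text{and}\qquad e(v)<e(w)+\lambda(v-w),
\]
which is absurd. So the volumes agree, and the solutions are translates.

\emph{Existence.} Let $(\lambda_v,K_v)$ be given by Lemma \ref{lem_exist}(a), with the centroid of $K_v$ at the origin. By (F4) and the uniqueness of minimizers, $K_v$ depends continuously on $v$. So does $\lambda_v$, as one sees by taking total masses in $\lambda_vS(K_v)=\cS(K_v)+\mu$. By \eqref{eq_slope},
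\[
\frac{e(v)}{Nv}\leq\lambda_v\leq\frac{e(v)}v .
\]
By scaling, $e(v)\leq v^{1-1/N}e(1)$ for $v\geq1$, and the reverse inequality holds for $v\leq1$. Hence $\lambda_v\to0$ as $v\to\infty$ and $\lambda_v\to\infty$ as $v\to0$. So $\lambda_v$ takes every positive value.
\end{proof}

\subsection{Containers}

\begin{proof}[Proof of Corollary \ref{cor_profile}]
Let $e^t<|\Omega|$ and take $K$ from Lemma \ref{lem_exist}(b) with $v=e^t$. By \eqref{eq_main} and \eqref{eq_slack}, every body $L\subset\Omega'$ of volume $e^{t'}$ satisfies
\begin{equation}\label{eq_support}
\frac{\PP(L)}{|L|}\geq\frac{\PP(K)}{|K|}-\frac1{|K|}\int(h_{\Omega'}-h_\Omega)\,d\mu_K-\Big(\frac{\PP(K)}{|K|}-\lambda\Big)(t'-t),
\end{equation}
with equality only if $L$ is a translate of $K$. The choice $(\Omega',t')=(\Omega,t)$ shows that $K$ is the unique minimizer up to translation.

The right-hand side of \eqref{eq_support} is affine in $(\Omega',t')$. Taking for $(\Omega,t)$ the intermediate point and averaging over the two endpoints gives convexity. If $e^t=|\Omega|$ at the intermediate point, the equality case of the Brunn--Minkowski inequality shows that $\Omega_0$ and $\Omega_1$ are translates and $t_0=t_1$. Then there is nothing to prove.
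\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cheeger}]
Let $\PP=P_k$, take $K$ from Lemma \ref{lem_exist}(c), and set $\pi_\Omega=\mu_K/|K|$. The last term of \eqref{eq_support} now vanishes, so
\begin{equation}\label{eq_tangent}
\Lambda_k(\Omega')\geq\Lambda_k(\Omega)-\int(h_{\Omega'}-h_\Omega)\,d\pi_\Omega\qquad\text{for all }\Omega'.
\end{equation}
Equality forces every $k$-Cheeger set of $\Omega'$ to be a translate of $K$.

(1) All $k$-Cheeger sets of $\Omega$ are translates of $K$. Suppose that $K+x\subset\Omega$. The bodies $K+[0,tx]$ are admissible, so \eqref{eq_var} shows that $\lambda|\cdot|-P_k$ does not decrease along them. Hence $K+[0,x]$ is also a $k$-Cheeger set of $\Omega$, which forces $x=0$.

(2) By \eqref{eq_tangent}, $\Lambda_k$ is convex under Minkowski combinations. It is homogeneous of degree $-k$, so the inequality follows by rescaling to $\Lambda_k(\Omega_0)=\Lambda_k(\Omega_1)$. After this rescaling, equality forces the two $k$-Cheeger sets to be translates. Conversely, if they are translates, then $\int(h_{\Omega_1}-h_{\Omega_0})\,d\pi_{\Omega_0}=0$ by \eqref{eq_slack}, and \eqref{eq_tangent} gives equality.

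(3) Combine \eqref{eq_tangent} with $\Lambda_k(\Omega+tL)\leq P_k(K+tL)/|K+tL|$.

(4) The measure $\pi_\Omega$ is centred. If it were concentrated on $x^\perp$ with $x\neq0$, then by \eqref{eq_tangent} both $K$ and $K+x$ would be $k$-Cheeger sets of $\Omega+[0,x]$, against (1). If $\pi_\Omega=\pi_{\Omega'}$, adding \eqref{eq_tangent} to the inequality with the roles exchanged shows that both are equalities. This proves uniqueness.

For existence, note that $\int h_L\,d\pi\geq c\operatorname{diam}L$. So $P_k(L)(\int h_L\,d\pi)^k$ has a minimizer $K$ among bodies of volume $1$. Let $t=kP_k(K)/\int h_K\,d\pi$. By the inequality between arithmetic and geometric means, $K$ also minimizes $P_k(L)+t\int h_L\,d\pi$ at volume $1$. By Lemma \ref{lem_exist}(a) and Theorem \ref{thm_ineq}, $K$ is $\lambda$-admissible with $\mu_K=t\pi$, for some $\lambda$. Now \eqref{eq_slope} gives $\lambda=P_k(K)/|K|$, so $K$ is its own $k$-Cheeger set by \eqref{eq_main}, and $\pi_K=t\pi$. Since $\pi_{cK}=c^{-k-1}\pi_K$, a dilate of $K$ solves the problem.
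\end{proof}

\section{Some further remarks and extensions}\label{sec_further}

\subsection{Smooth data}

\begin{theorem}\label{thm_reg}
If $\mu=f\HH$ is centred and $0<f\in C^\infty(\Sp)$, then the solution of \eqref{eq_mink} is smooth.
\end{theorem}

\begin{proof}
By uniqueness it suffices to construct a smooth solution of
\begin{equation}\label{eq_pde}
H(R^{-1})+f/\det R=\lambda,\qquad R=\nabla^2h+hI>0 .
\end{equation}
We use the continuity method along $1-s+sf$, starting from a ball.

\emph{Step 1: closedness.} The estimate is of classical type; compare \cite{GZ}. The left-hand side of \eqref{eq_pde} is convex and decreasing in $R$. Let $-A$ be its derivative with respect to $R$. Differentiating twice and writing $f/\det R=\exp(\log f-\log\det R)$, we get
\[
A^{il}\Delta R_{il}\geq-\lambda\|\Delta\log f\|_\infty .
\]
Also $A^{il}R_{il}\leq(N-1)\lambda$. If $\kappa$ is the largest principal curvature, then $\tr A\geq\lambda\kappa/(N-1)$, and $\kappa\geq c>0$ by \eqref{eq_pde}. At a maximum point of $\tr R$, the identity
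\[
\nabla_{il}\tr R=\Delta R_{il}-(N-1)R_{il}+\delta_{il}\tr R
\]
therefore gives $\tr R\leq C$. Since $\det R\geq f/\lambda$, the equation is uniformly elliptic. The Evans--Krylov and Schauder estimates then apply, modulo linear functions.

\emph{Step 2: openness.} Let $K$ be a smooth solution, and let $\mathcal L$ be the linearization of the density of $\mu_K$ with respect to $h_K$. It is elliptic and self-adjoint, and $Q(g)=\int g\mathcal Lg$ is the second variation of $\lambda|\cdot|-J$ at its critical point $K$. Pressure measures are centred, so it suffices to show that $\ker\mathcal L$ consists of linear functions.

By \eqref{eq_samevol}, $Q\leq0$ on the hyperplane $Z=\{g:\int g\,dS(K)=0\}$. By homogeneity,
\[
Q(h_K)=(N-1)\int h_K\,d\mu+\sum_kk(N-k)\alpha_kP_k(K)>0 .
\]
Let $\mathcal Lg=0$. Then $g\in Z$, since otherwise $Q$ would be non-positive everywhere.

Let $L_t$ have support function $h_K+tg$. Then $|L_t|=|K|+O(t^2)$, and
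\[
|K|\,D^0(K,L_t)=-\tfrac12t^2Q(g)+O(t^3)=O(t^3).
\]
Let $b$ be the derivative of $\alpha_j|K|^{-1}\int\varphi\,d\Sigma_{j-1}(L_t)$ at $t=0$. Proposition \ref{prop_pert} and \eqref{eq_deps} give
\[
b\eps t\geq-C\big(\eps^2+|\eps|t^2+|t|^3\big).
\]
Choosing $\eps=-\delta bt$ with $\delta>0$ small and letting $t\to0$, we find $b=0$.

Thus the linearization of $S_{N-j}$ at $K$ annihilates $g$. In terms of mixed volumes, for small $t$,
\[
V(L_t,L_t,\mathbf C)=V(L_t,K,\mathbf C)=V(K,K,\mathbf C),\qquad\mathbf C=(K[N-j-1],B[j-1]).
\]
For smooth reference bodies, equality in the Aleksandrov--Fenchel inequality holds only for homothetic pairs \cite[Section 7.6]{Sch}. Hence $L_t$ is a translate of $K$, and $g$ is linear.
\end{proof}

\subsection{Some open problems}

\begin{oproblem}[Anisotropic energies]
Replace $B$ by a smooth Wulff shape. The transport argument works as soon as a potential satisfying \eqref{eq_cone} is available, but Step 3 of Proposition \ref{prop_lift} has no evident substitute. For which Wulff shapes does Theorem \ref{thm_mink} hold for all measures?
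\end{oproblem}

\begin{oproblem}[Lower leading order]
Does a non-negative measure $S_l-\sum_{j<l}c_jS_j$, with $l<N-1$ and $c_j\geq0$, determine a suitably admissible body? The lifting still applies, but a replacement for the Brenier map and for the pointwise estimate is needed.
\end{oproblem}

\appendix
\section{Examples}

In both examples $N=3$ and $\PP=P$.

\begin{example}[Parallel bodies]
For $K=L+B/\lambda$ the Steiner formula gives $\mu_K=\lambda S(L)-\lambda^{-1}\mathcal H^2$. In this case the solution of \eqref{eq_mink} is therefore a parallel body of the solution of a classical Minkowski problem. For $N\geq4$ the same substitution leaves terms of intermediate order.
\end{example}

\begin{example}[Admissibility is needed]\label{ex_cap}
Let $\lambda=2$, and let $K$ be the convex hull of $B$ and an exterior point. If the conical part has half-angle $\gamma$, its generators have length $l=\cot\gamma$ and its area is $\pi l\cos\gamma$. The integral of the sum of the principal curvatures over it is $2\pi l\cos\gamma$. By rotational symmetry, $2S(K)=\Sigma_1(K)$ on the circle of its normals. The same holds on the normals of the spherical part, and both measures vanish inside the normal cone at the vertex. So $K$ and $B$ both solve \eqref{eq_mink} with $\mu=0$. Only $B$ is admissible, because $R_K=0$ inside that normal cone.
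\end{example}

\end{document}
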